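\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\TV{\mathrm{TV}}
\def\Ent{\mathrm{Ent}}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Error estimate for the hydrodynamic limit of the asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Summary. } We consider a finite range asymmetric exclusion process on the
$d$-dimensional discrete torus of side $N$, in the Euler scaling, with a $BV$ initial
profile. We show that its law stays within $O(N^{-\alpha})$ per site, in transport
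distance, of the product measure built on the entropy solution, where
$\alpha=\min(d/(3d+4),1/4)$. The estimate holds on every bounded time interval. To our
knowledge, it is the first rate of convergence in dimension $d\geq2$ which remains valid
after shocks have formed.

\section{Introduction}\label{s1}

The asymmetric exclusion process is the basic particle model for a nonlinear conservation
law. Particles jump on a lattice with a drift, and jumps to occupied sites are cancelled.
When space and time are rescaled by a large factor $N$, the density follows the entropy
solution of an equation of Burgers type. Rost~\cite{Rost} proved this for the totally
asymmetric process on $\Z$ with step data. The general theorem, valid in all dimensions and
for all times, is due to Rezakhanlou~\cite{Rez}, and Landim~\cite{Landim} established the
conservation of local equilibrium; see~\cite[Chapters 8 and 9]{KL}. These general theorems
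give no speed of convergence. Two facts explain why such a speed is difficult to obtain.
\medskip

{\it 1.} The problem changes when the first shock appears. For smooth solutions, one can
use the relative entropy method of Yau~\cite{Yau}, which lends itself to precise estimates
(see Jara and Menezes~\cite{JM} for weakly asymmetric dynamics). But these estimates grow
exponentially with the Lipschitz norm of the solution, which blows up in finite time.
\medskip

{\it 2.} Dimension one is special. There, a configuration is the gradient of a height
function, and variational or constructive proofs are available~\cite{Sep,BGRS}. For nearest
neighbour jumps and particular data, exact formulas give very fine information on the
height; see for instance~\cite{Joh,ACG}. For $d\geq2$ there is no height function. The proof
in~\cite{Rez} goes through compactness and the uniqueness of measure-valued solutions.
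\medskip

The work closest to ours in spirit is that of Menegaki and Mouhot~\cite{MM}. They obtain
rates for attractive systems from a consistency and stability argument in transport
distance. They treat the diffusive scaling, in which the limit is regular. In the Euler
scaling, with $d\geq 2$ and past the time of shocks, we know of no previous rate.

In Theorem~\ref{thm} we prove an algebraic rate in every dimension, for every $BV$ profile.
The error is measured in a strong sense: the process can be coupled with independent
Bernoulli variables, whose means are given by the entropy solution, so that the expected
proportion of sites where they differ is $O(N^{-\alpha})$. We do not claim that the exponent
is optimal.

The guiding idea comes from numerical analysis. Finite Volume schemes on unstructured
meshes are stable in $L^1$ but satisfy no uniform $BV$ bound, so that the estimate of
Kuznetsov~\cite{Kuz} deteriorates (see~\cite{EGH}). Merlet and Vovelle~\cite{MV} recovered
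the optimal rate for linear advection. They arranged for the consistency error to be
carried by a thin layer, whose volume is bounded by the total variation of the data. On that
layer, they controlled it by the dissipation of an energy, through the Cauchy-Schwarz
inequality. A particle system has the same features as such a scheme: it is stable in $L^1$,
its configurations have no regularity, and it dissipates an entropy. We apply their argument
to it. For this purpose we need a reference profile which concentrates the effect of the
shocks on a layer, and an error functional which can be localized to this layer.

\medskip

The rest of this introduction presents the equation, the process, the results and an outline
of the proof. Section~\ref{s2} collects known facts. The reference profile is built in
Section~\ref{s3}, and the error functional is studied in Section~\ref{s4}.
Section~\ref{s5} contains two entropy estimates. The main results are proved in
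Section~\ref{s6}.

\subsection*{Notations}

We set $\T_N=(\Z/N\Z)^d$ and write $e_1,\dots,e_d$ for the canonical basis. A \emph{bond} is
a pair $\{x,x+e_i\}$. For $v:\T_N\to\R$, the norms $\|v\|_q$ refer to the counting measure,
$v^z$ is the translate $v^z_x=v_{x+z}$, and
$$
\|\nabla v\|_\infty:=\max_i\|v^{e_i}-v\|_\infty,\qquad \TV(v):=\sum_i\|v^{e_i}-v\|_1 .
$$
A \emph{profile} is a function $v:\T_N\to[0,1]$ and a \emph{configuration} is a function
$\eta:\T_N\to\{0,1\}$. We denote by $\nu_v$ the law under which the $\eta_x$ are independent
with means $v_x$. The integral of $F$ against $\mu$ is written $\mu(F)$.
\smallskip

Let $\cF$ be the set of functions on configurations such that
$|F(\eta)-F(\eta')|\leq\|\eta-\eta'\|_1$. The transport distance is
$$
W(\mu,\mu'):=\sup_{F\in\cF}\big(\mu(F)-\mu'(F)\big).
$$
By Kantorovich duality, it is the minimum of $\mathbf{E}\|\eta-\eta'\|_1$ over the couplings
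of $\mu$ and $\mu'$. In particular $W(\nu_v,\nu_{v'})=\|v-v'\|_1$.
\smallskip

Permutations $\sigma$ of the sites act on configurations, and $\sigma_{xy}$ is the exchange
of $x$ and $y$. We set
$$
\delta_\sigma(\mu):=\sum_\eta|\mu(\sigma\eta)-\mu(\eta)|,
$$
and we write $\delta_{xy}$, or $\delta_b$ for a bond $b=\{x,y\}$, when $\sigma=\sigma_{xy}$.
The triangle inequality gives $\delta_{\sigma\sigma'}\leq\delta_\sigma+\delta_{\sigma'}$.

\subsection{The conservation law}

Given $m\in\R^d$ and $u_0:\R^d/\Z^d\to[0,1]$, we consider
\begin{equation}\label{PB}
u_t+\mathrm{div}\big(m\,u(1-u)\big)=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
By the theorem of Kruzhkov~\cite{Kru}, this problem has a unique entropy solution. It takes
values in $[0,1]$, the $L^1$-distance between two solutions is nonincreasing, and
$\|u(\cdot,t)\|_{TV}\leq\|u_0\|_{TV}$. We denote by $u^N_x(t)$ the mean of $u(\cdot,t)$ over
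the cube $x/N+[0,1/N)^d$. Then
\begin{equation}\label{TVu}
\TV(u^N(t))\leq d\,N^{d-1}\|u_0\|_{TV}.
\end{equation}

\subsection{The exclusion process}

Let $p:\Z^d\setminus\{0\}\to\R_+$ have finite support and satisfy
\begin{equation}\label{irred}
p(e_i)+p(-e_i)>0,\qquad 1\leq i\leq d .
\end{equation}
Totally asymmetric jumps are allowed. The exclusion process on $\T_N$ has the generator
$$
\cL F(\eta):=\sum_{x,k}p(k)\,\eta_x(1-\eta_{x+k})\big(F(\sigma_{x,x+k}\eta)-F(\eta)\big).
$$
We denote by $P_t=e^{t\cL}$ its semigroup and by $\mu_t$ its law at time $t$. The vector in
\eqref{PB} is the drift $m:=\sum_k p(k)\,k$. Time $t$ for the equation corresponds to time
$Nt$ for the process.

\subsection*{Main results}

We fix $T\geq0$ and assume that $u_0$ has bounded variation. We set
$$
M:=1+\|u_0\|_{TV},\qquad \alpha:=\min\Big(\frac{d}{3d+4},\frac14\Big).
$$
Thus $\alpha=1/7,\ 1/5,\ 3/13$ for $d=1,2,3$, and $\alpha=1/4$ for $d\geq4$. Throughout the
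paper, $C$ and $c$ are positive constants which depend only on $d$, $p$ and $T$.

\begin{theorem}\label{thm}
For every $N$, every initial law $\mu_0$ and every $t\in[0,T]$,
\begin{equation}\label{main}
\frac1{N^d}W\big(\mu_{Nt},\nu_{u^N(t)}\big)\leq
\frac1{N^d}W\big(\mu_0,\nu_{u^N(0)}\big)+CM\,N^{-\alpha}.
\end{equation}
\end{theorem}

The usual forms of the hydrodynamic limit follow, with the same rate.

\begin{corollary}\label{cor}
Let $\mu_0=\nu_{u^N(0)}$ and $t\in[0,T]$.

\noindent{\rm (i)} Let $\Psi$ be a function of finitely many coordinates, and let
$\widetilde\Psi(a)$ be its mean under the Bernoulli product measure of density $a$. There is
a constant $C_\Psi$, depending only on $\Psi$, $d$, $p$ and $T$, such that
$$
\frac1{N^d}\sum_x\Big|\int\Psi(\eta^x)\,d\mu_{Nt}(\eta)-\widetilde\Psi(u^N_x(t))\Big|
\leq C_\Psi M\,N^{-\alpha}.
$$
{\rm (ii)} Divide $\T_N$ into boxes with sides between $n$ and $2n$, and let $w_x(\eta)$ be
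the mean of $\eta$ over the box containing $x$. Then
$$
\frac1{N^d}\int\|w(\eta)-u^N(t)\|_1\,d\mu_{Nt}(\eta)\leq
CM\Big(N^{-\alpha}+n^{-d/2}+\frac nN\Big).
$$
\end{corollary}

\begin{remark}[On the exponent]
For $d\geq2$, the exponent in \eqref{main} cannot exceed $1/2$ in general. Take nearest
neighbour jumps with $p(e_2)=p(-e_2)$, let $u_0$ be the characteristic function of
$\{0<y_2<1/2\}$, and let $\mu_0=\nu_{u^N(0)}$. The solution of \eqref{PB} is stationary. The
mean density of the process depends only on $x_2$ and solves a discrete heat equation. For
$t>0$, the left hand side of \eqref{main} is therefore at least of order $N^{-1/2}$. We leave
open the gap between $\alpha$ and $1/2$.
\end{remark}

\begin{remark}[Rough data]
Suppose that $\|u_0(\cdot+y)-u_0\|_{L^1}=O(|y|^\beta)$ with $0<\beta<1$. Mollifying $u_0$ at
scale $N^{-\alpha}$ changes it by $O(N^{-\alpha\beta})$ in $L^1$ and gives
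$M=O(N^{\alpha(1-\beta)})$. Since \eqref{PB} is contractive in $L^1$, estimate \eqref{main}
holds for such data with the error $O(N^{-\alpha\beta})$.
\end{remark}

\subsection{Sketch of the proof of Theorem~\ref{thm}}

We use four parameters:
\begin{equation}\label{param}
\theta:=N^{-\alpha},\qquad \ell:=\lceil\theta^{-2/d}\rceil,\qquad
L:=\lceil\theta N\rceil,\qquad \lambda:=\frac1{\theta^2N}.
\end{equation}
Here $\theta$ is the accuracy, $\ell$ the side of the boxes over which particles are counted,
$L$ the size of the translations over which we average, and $\lambda$ a maximal slope.

We compare $\mu_t$ with $\nu_{v(t)}$, for a suitable profile $v(t)$, by means of
\begin{equation}\label{defZ}
Z(\mu,v):=\sup_{F\in\cF}\big(\mu(F)-\Lambda_v(F)\big),\qquad
\Lambda_v(F):=\frac1\theta\log\nu_v(e^{\theta F}).
\end{equation}
This expression comes from the dual form of transport-entropy inequalities~\cite{BG}. It
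differs from $W(\mu,\nu_v)$ by at most $\theta N^d$, and it dissipates like a relative
entropy. Suppose that $v$ solves the mean field equation of the process and that
$\|\nabla v\|_\infty\leq2\lambda$. Then the dissipation absorbs the main part of the
consistency error, and $Z$ grows at a rate at most $C\theta\,\TV(v)$ (Lemma~\ref{lemflow}).

Shocks would destroy the bound on the slope. So, at intervals of order $1/\lambda$, we
project $v$ on the set $\{\|\nabla v\|_\infty\leq\lambda\}$. There are about $\theta^{-2}$
projections, but each of them modifies $v$ only on a layer which fills a fraction
$O(M\theta^2)$ of the torus (Lemma~\ref{lemref}). The jump of $Z$ at a projection is bounded
by the jump of an ordinary $L^1$-distance, plus an error supported on the layer
(Lemma~\ref{lemjump}). The size of this error is $\theta+\ell\,\delta_b(\mu_t)$ per site.

Finally we average over translations of $v$ of size $L$, in space and in time. The jumps of
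the $L^1$-distance are then bounded by the decrease of $\|v\|_2^2$ (Lemma~\ref{lemproj}).
The Cauchy-Schwarz inequality and a local bound on the entropy dissipation of the process
(Lemma~\ref{lemdiss}) show that $\delta_b(\mu_t)$ is at most $CL^{-1/2}$ on average. The
parameters are chosen so that $\ell L^{-1/2}\leq C\theta$.

\section{Classical results}\label{s2}

We first record the relations between the parameters \eqref{param}. Set
$g:=\sum_{n=1}^{2\ell}n^{1-d}$. Since $N\geq\theta^{-4}$ and $N\geq\theta^{-3-4/d}$, we have
\begin{gather}
\ell^{-d/2}\leq\theta,\qquad \frac1{\lambda L}\leq\theta,\qquad
\ell L^{-1/2}\leq C\theta,\label{P1}\\
\ell\lambda\leq C\theta^{1+2/d},\qquad \lambda\,(g+\theta^2\ell^2)\leq C\theta^2.\label{P2}
\end{gather}
For the last inequality, note that $\lambda=\theta^5$ and $g+\theta^2\ell^2\leq C\theta^{-2}$
if $d=1$; that $\lambda=\theta^3$ and $g+\theta^2\ell^2\leq C(1+|\log\theta|)$ if $d=2$; and
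that $\lambda\leq\theta^2$ and $g+\theta^2\ell^2\leq C$ if $d\geq3$.

As $W\leq N^d$, it is enough to prove Theorem~\ref{thm} for $N$ larger than a constant. Let
$r$ be the largest value of $|k|_1$ on the support of $p$. We may then assume that
$\theta<1/2$, that $L+1$ and $2d\ell+r$ are smaller than $N/4$ and, by \eqref{P2}, that
\begin{equation}\label{osc}
\|\nabla v\|_\infty\leq4\lambda\ \mbox{ and }\ |x-y|_1\leq 2d\ell+r
\quad\Longrightarrow\quad|v_x-v_y|\leq\theta/2 .
\end{equation}

\subsection*{Stability and concentration}

Under the basic coupling of two exclusion processes, the number of sites where they differ
never increases~\cite[Chapter VIII]{Lig}. This gives the following statement.

\begin{proposition}\label{propstab}
We have $P_t\cF\subset\cF$ for $t\geq0$. The distance $W(\mu_t,\mu'_t)$ between the laws of
two copies of the process is nonincreasing.
\end{proposition}

If $F\in\cF$ depends on $n$ coordinates only, the Jensen inequality and the bounded
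differences inequality~\cite{McD} give
\begin{equation}\label{conc}
\nu_v(F)\leq\Lambda_v(F)\leq\nu_v(F)+\theta n/8 .
\end{equation}

\subsection*{The mean field scheme}

Neglecting correlations in the evolution of the mean density leads to
\begin{equation}\label{MF}
\frac{dv_x}{dt}=\sum_kp(k)\big(v_{x-k}(1-v_x)-v_x(1-v_{x+k})\big).
\end{equation}

\begin{proposition}\label{propMF}
Let $v$ and $v'$ solve \eqref{MF} with initial values in $[0,1]$.

\noindent{\rm (i)} The values of $v(t)$ stay between $\min v(0)$ and $\max v(0)$. The
quantities $\|v-v'\|_1$, $\TV(v)$ and $\|v\|_2$ are nonincreasing, and
$\|dv/dt\|_1\leq C\,\TV(v)$.

\noindent{\rm (ii)} Let $C_0:=2\sum_kp(k)|k|_1$ and $\tau:=1/(2C_0\lambda)$. If
$\|\nabla v(0)\|_\infty\leq\lambda$, then $\|\nabla v(t)\|_\infty\leq2\lambda$ for
$0\leq t\leq\tau$.

\noindent{\rm (iii)} If $v(0)=u^N(0)$, then $\|v(Nt)-u^N(t)\|_1\leq CMN^{d-1/2}$ for
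$t\in[0,T]$.
\end{proposition}

{\bf Proof of Proposition~\ref{propMF}:} The flux $\Phi(a,b)=a(1-b)$ is nondecreasing in $a$
and nonincreasing in $b$ on $[0,1]^2$. The scheme thus preserves order, mass and constants,
so that it is contractive for $\|\cdot\|_1$ by~\cite{CT}. Comparing $v$ with its translates
gives the decrease of $\TV(v)$. Comparing it with constants, and using
$a^2=\int_0^1|a-\kappa|\,d\kappa+a-1/2$, gives the decrease of $\|v\|_2$. The bound on $dv/dt$
is read on \eqref{MF}.

For (ii), set $\tilde v=v^{e_i}$ and $q=\tilde v-v$. Then
$$
\frac{dq_x}{dt}=\sum_kp(k)\Big((1-\tilde v_x)(q_{x-k}-q_x)+v_x(q_{x+k}-q_x)
+(\tilde v_{x+k}-\tilde v_x+v_x-v_{x-k})\,q_x\Big).
$$
Evaluating at an extremum of $q$, we obtain
$\frac d{dt}\|\nabla v\|_\infty\leq C_0\|\nabla v\|_\infty^2$ for almost every $t$, whence
(ii).

Point (iii) is the error estimate of Kuznetsov~\cite{Kuz} for monotone, conservative and
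consistent schemes on a Cartesian grid of step $1/N$ (see~\cite{San} for schemes which are
continuous in time). It uses (i) and the entropy inequalities
$$
\frac d{dt}|v_x-\kappa|\leq\sum_kp(k)\big(\Phi_\kappa(v_{x-k},v_x)-\Phi_\kappa(v_x,v_{x+k})\big),
$$
where $\Phi_\kappa(a,b)=\Phi(a\vee\kappa,b\vee\kappa)-\Phi(a\wedge\kappa,b\wedge\kappa)$ and
$\kappa\in[0,1]$. \qed

\subsection*{A random path}

The next lemma is a version of the flow lemma of~\cite{JM}. We obtain it from P\'olya's urn,
as in~\cite{LP}.

\begin{lemma}\label{lempath}
Let $k\in\Z^d\setminus\{0\}$. There is a random nearest neighbour path which starts at $k$,
avoids $0$, has no loop and makes fewer than $2\ell$ steps, with the following properties.
If $q_k(y)$ is the probability that it ends at $y$, and $\varphi_k(b)$ the probability that
it crosses the oriented bond $b$, then
$$
q_k\leq C\ell^{-d},\qquad\sum_b\varphi_k(b)\leq2\ell,\qquad\sum_b\varphi_k(b)^2\leq Cg .
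$$
\end{lemma}

{\bf Proof of Lemma~\ref{lempath}:} By reflection we may assume that all $k_i$ are
nonnegative. Run P\'olya's urn, starting from one ball of each of $d$ colours, and make the
step $e_i$ when colour $i$ is drawn. After $n$ steps, the displacement is uniformly
distributed over the points of $\Z_+^d$ whose coordinates sum to $n$. There are at least
$c(n+1)^{d-1}$ such points. Stop the path at an independent time, uniform in
$\{\ell,\dots,2\ell-1\}$. The first two bounds follow. The bonds which can be used at step
$n+1$ have total probability at most $1$, and each has probability at most $C(n+1)^{1-d}$.
This gives the third bound. \qed

\section{The reference profile}\label{s3}

Let $\Pi$ be the projection, for the norm $\|\cdot\|_2$, on the convex set
$\{v:\|\nabla v\|_\infty\leq\lambda\}$. Such slope constraints are used in models of
sandpiles~\cite{AEW}. We write $\av_z$ for the mean over $z\in\{0,\dots,L-1\}^d$.

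\begin{lemma}\label{lemproj}
Let $v$ be a profile.

\noindent{\rm (i)} The values of $\Pi v$ lie between $\min v$ and $\max v$, and
$\TV(\Pi v)\leq\TV(v)$.

\noindent{\rm (ii)} The set $\{x:(\Pi v)_x\neq v_x\}$ has at most $2\,\TV(v)/\lambda$
elements.

\noindent{\rm (iii)} We have $\|\Pi v\|_2\leq\|v\|_2$ and, for every $w:\T_N\to\R$,
$$
\av_z\Big(\|w-(\Pi v)^z\|_1-\|w-v^z\|_1\Big)\leq\frac{\|v\|_2^2-\|\Pi v\|_2^2}{\lambda L}.
$$
\end{lemma}

{\bf Proof of Lemma~\ref{lemproj}:} Set $v'=\Pi v$. The constraints are linear, so Lagrange
multipliers exist. They provide numbers $j_{xy}=-j_{yx}$, indexed by neighbouring sites, such
that
\begin{equation}\label{KKT}
v'_x-v_x=\sum_yj_{xy},\qquad\qquad j_{xy}>0\ \Longrightarrow\ v'_y-v'_x=\lambda .
\end{equation}
Truncating $v'$ at $\min v$ and $\max v$ preserves the constraints and does not increase the
distance to $v$. This proves the first part of (i).

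Let $\tilde v'=\Pi\tilde v$, with multipliers $\tilde j$, and let
$\epsilon_x=\sgn(v'_x-\tilde v'_x)$. From \eqref{KKT},
$$
\|v'-\tilde v'\|_1\leq\|v-\tilde v\|_1-\sum_{\{x,y\}}(\epsilon_y-\epsilon_x)(j_{xy}-\tilde j_{xy}),
$$
where the sum is over bonds. If $\epsilon_y>\epsilon_x$, then
$v'_y-v'_x>\tilde v'_y-\tilde v'_x$. The first difference is thus larger than $-\lambda$ and
the second is smaller than $\lambda$, so that $j_{xy}\geq0\geq\tilde j_{xy}$. Hence $\Pi$ is
contractive for $\|\cdot\|_1$. Taking $\tilde v=v^{e_i}$ completes the proof of (i).

If $v'_x\neq v_x$, then $x$ belongs to a bond on which $v'$ varies by $\lambda$. There are at
most $\TV(v')/\lambda$ such bonds, which gives (ii).

Set $J=\sum_{\{x,y\}}|j_{xy}|$. By \eqref{KKT},
\begin{equation}\label{energy}
\|v\|_2^2-\|v'\|_2^2\geq2\sum_x(v_x-v'_x)v'_x=2\sum_{\{x,y\}}j_{xy}(v'_y-v'_x)=2\lambda J .
\end{equation}
Let now $\kappa\in\R$, $\phi:\T_N\to\R_+$ and $\epsilon_y=\sgn(v'_y-\kappa)$. We have
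$|v'_y-\kappa|-|v_y-\kappa|\leq\epsilon_y(v'_y-v_y)$ and
$j_{yy'}(\epsilon_{y'}-\epsilon_y)\geq0$. Therefore
$$
\sum_y\phi_y\big(|v'_y-\kappa|-|v_y-\kappa|\big)\leq
-\sum_{\{y,y'\}}j_{yy'}(\phi_{y'}\epsilon_{y'}-\phi_y\epsilon_y)\leq
\sum_{\{y,y'\}}|j_{yy'}|\,|\phi_{y'}-\phi_y| .
$$
Take $\kappa=w_x$ and $\phi_y=\rho(y-x)$, where $\rho$ is the uniform probability on
$\{0,\dots,L-1\}^d$, and sum over $x$. Since $\|\rho^{e_i}-\rho\|_1=2/L$, the left hand side
of (iii) is at most $2J/L$. We conclude with \eqref{energy}. \qed

\medskip

Let $\bar v$ be the solution of \eqref{MF} whose initial value is $u^N(0)$ truncated to the
interval $[\theta,1-\theta]$. By Proposition~\ref{propMF},
\begin{equation}\label{vbar}
\|\bar v(Nt)-u^N(t)\|_1\leq CM\theta N^d,\qquad 0\leq t\leq T .
\end{equation}
Set $t_n=n\tau$ for $n\geq0$. The \emph{reference profile} $v$ is the right continuous
function of time which solves \eqref{MF} on each interval $[t_n,t_{n+1})$ and satisfies
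$$
v(t_0-):=\bar v(0),\qquad v(t_n)=\Pi\,v(t_n-).
$$
The \emph{layer} at time $t_n$ is the set $A_n:=\{x:v_x(t_n)\neq v_x(t_n-)\}$. We also set
$E_n:=\|v(t_n-)\|_2^2-\|v(t_n)\|_2^2\geq0$.

\begin{lemma}\label{lemref}
For every $t\geq0$, the profile $v(t)$ takes values in $[\theta,1-\theta]$, and
$\|\nabla v(t)\|_\infty\leq2\lambda$, $\TV(v(t))\leq CMN^{d-1}$. Moreover
\begin{equation}\label{layer}
\sum_{n\geq0}E_n\leq N^d,\qquad\sum_{0<t_n\leq NT+L}|A_n|\leq CMN^d .
\end{equation}
Finally, for $t\geq0$, $s\in[0,L]$ and $z\in\{0,\dots,L-1\}^d$,
\begin{equation}\label{close}
\|v^z(t+s)-\bar v(t)\|_1\leq CM\theta N^d .
\end{equation}
\end{lemma}

{\bf Proof of Lemma~\ref{lemref}:} The first three properties follow from \eqref{TVu},
Proposition~\ref{propMF} and Lemma~\ref{lemproj}. The norm $\|v\|_2$ does not increase
between projections, which gives the bound on $\sum E_n$. The second sum in \eqref{layer} has
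at most $(NT+L)/\tau\leq C\lambda N$ terms, and each of them is at most $CMN^{d-1}/\lambda$.

Consider $\av_z\|\bar v(t)-v^z(t)\|_1$. Before the first projection, it is at most
$L\,\TV(\bar v(0))$. It does not increase between projections, and it increases by at most
$E_n/(\lambda L)$ at time $t_n$. Since $\|v^z-v\|_1\leq L\,\TV(v)$, we deduce from \eqref{P1}
that
$$
\|\bar v(t)-v(t)\|_1\leq2L\,\TV(\bar v(0))+\frac{N^d}{\lambda L}\leq CM\theta N^d .
$$
We apply this at time $t+s$ and use
$\|\bar v(t+s)-\bar v(t)\|_1\leq CL\,\TV(\bar v(0))$ to get \eqref{close}. \qed

\section{The error functional}\label{s4}

For a function $H$ of the configuration, set $D_xH:=H|_{\eta_x=1}-H|_{\eta_x=0}$. The mean
$\nu_v(H)$ is affine in each $v_x$, with derivative $\nu_v(D_xH)$. In this section, $v$ and
$v'$ are arbitrary profiles and $Z$ is defined by \eqref{defZ}.

\begin{lemma}\label{lemZ}
We have $W(\mu,\nu_v)-\theta N^d\leq Z(\mu,v)\leq W(\mu,\nu_v)$ and
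$$
|Z(\mu,v)-Z(\mu,v')|\leq2\|v-v'\|_1 .
$$
\end{lemma}

{\bf Proof of Lemma~\ref{lemZ}:} The first claim follows from \eqref{conc}. For $F\in\cF$ we
have $|D_xe^{\theta F}|\leq(e^\theta-1)e^{\theta F}\leq2\theta e^{\theta F}$. Hence
$|\partial\Lambda_v(F)/\partial v_x|\leq2$, which gives the second. \qed

\medskip

We fix a partition of $\T_N$ into boxes with sides between $\ell$ and $2\ell$, and we denote
by $w_x=w_x(\eta)$ the mean of $\eta$ over the box containing $x$. The point of the next
lemma is that its error terms involve only the sites at which the profile is modified.

\begin{lemma}\label{lemjump}
Assume that $\|\nabla v\|_\infty\leq2\lambda$ and $\|\nabla v'\|_\infty\leq2\lambda$, and let
$A=\{x:v_x\neq v'_x\}$. For every law $\mu$,
\begin{multline}\label{jump}
Z(\mu,v')-Z(\mu,v)\leq\mu\big(\|w-v'\|_1-\|w-v\|_1\big)\\
+C\theta|A|+C\ell\sum_{x\in A}\sum_{i=1}^d\delta_{x,x+e_i}(\mu).
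\end{multline}
\end{lemma}

{\bf Proof of Lemma~\ref{lemjump}:} By \eqref{osc}, each of $v$, $v'$ and $v-v'$ oscillates by
at most $\theta$ in every box. Let $I$ be the union of the boxes contained in $A$. Let $v''$
be equal to $v'$ on $I$ and to $v$ elsewhere. In a box which is not contained in $A$, the
function $v-v'$ vanishes somewhere, so it is bounded by $\theta$. Thus
$\|v''-v'\|_1\leq\theta|A|$. By Lemma~\ref{lemZ}, it suffices to prove \eqref{jump} with $v''$
in place of $v'$.

Let $Z_0$ be the supremum in \eqref{defZ} restricted to the functions $F$ which do not depend
on the coordinates in $I$. It has the same value for $v$ and for $v''$. We shall prove that
\begin{align}
Z(\mu,v)&\geq Z_0+\sum_{x\in I}\mu(|w_x-v_x|)-C\theta|I|,\label{low}\\
Z(\mu,v'')&\leq Z_0+\sum_{x\in I}\mu(|w_x-v'_x|)+C\theta|I|
+C\ell\sum_{b\subset I}\delta_b(\mu).\label{up}
\end{align}
The lemma follows by subtraction. Below, $B$ ranges over the boxes contained in $I$, and we
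write $\eta(B)=\sum_{x\in B}\eta_x$, $v(B)=\sum_{x\in B}v_x$. Note that
$|B|^{1/2}\leq\theta|B|$ by \eqref{P1}.
\smallskip

{\it Lower bound.} The function $F_1=\sum_B|\eta(B)-v(B)|$ belongs to $\cF$ and satisfies
$F_1\geq\sum_{x\in I}|w_x-v_x|-\theta|I|$. By \eqref{conc},
$$
\Lambda_v(F_1)\leq\sum_B|B|^{1/2}+\theta|I|/8\leq2\theta|I| .
$$
If $F_0\in\cF$ does not depend on the coordinates in $I$, then $F_0+F_1\in\cF$ and
$\Lambda_v(F_0+F_1)=\Lambda_v(F_0)+\Lambda_v(F_1)$. Taking the supremum over $F_0$ gives
\eqref{low}.
\smallskip

{\it Upper bound.} Let $F\in\cF$. Denote by $\nu^I$ the integration of the coordinates in $I$
with respect to $\nu_{v'}$, the other coordinates being fixed. The function
$F_0=\theta^{-1}\log\nu^I(e^{\theta F})$ belongs to $\cF$ and does not depend on the
coordinates in $I$. Moreover $\Lambda_{v''}(F)=\Lambda_{v''}(F_0)$, and $F_0\geq\nu^I(F)$ by
the Jensen inequality. Let $SF$ be the mean of $F\circ\sigma$ when $\sigma$ permutes the sites
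of each box $B$ uniformly and independently. Then
\begin{equation}\label{split}
\mu(F)-\Lambda_{v''}(F)\leq Z_0+\mu\big(SF-\nu^I(F)\big)+\mu(F-SF).
\end{equation}

Fix $\eta$ and a box $B$. Order the sites of $B$ uniformly at random. Occupying the first
$\eta(B)$ sites gives a uniform permutation of $\eta$ in $B$. Occupying the first $K$ sites,
where $K$ is an independent binomial variable with $|B|$ trials and mean $v'(B)$, gives a
product measure with constant density $v'(B)/|B|$. These two configurations differ at
$|\eta(B)-K|$ sites, and the latter law is at distance at most $\theta|B|$ from the
restriction of $\nu_{v'}$ to $B$. Hence
\begin{equation}\label{up1}
SF-\nu^I(F)\leq\sum_B\big(|\eta(B)-v'(B)|+|B|^{1/2}+\theta|B|\big)
\leq\sum_{x\in I}|w_x-v'_x|+2\theta|I| .
\end{equation}

It remains to estimate $\mu(F-SF)$. For every $H\in\cF$ and all sites $x,y$,
\begin{equation}\label{swap}
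\mu(H-H\circ\sigma_{xy})=\frac12\sum_\eta\big(\mu(\eta)-\mu(\sigma_{xy}\eta)\big)
\big(H(\eta)-H(\sigma_{xy}\eta)\big)\leq\delta_{xy}(\mu).
\end{equation}
Let $x_1,\dots,x_n$ be a uniformly random enumeration of $B$, and let $j_1,\dots,j_n$ be
independent, with $j_i$ uniform in $\{i,\dots,n\}$. The product of the $n$ exchanges
$\sigma_{x_ix_{j_i}}$ is a uniform permutation of $B$. Each factor is either the identity or
the exchange of a uniformly distributed pair of distinct sites. The class $\cF$ is invariant
under permutations, so we may apply \eqref{swap} to all the factors of all the boxes in
succession. We obtain
$$
\mu(F-SF)\leq\sum_B\frac1{|B|-1}\sum_{x\neq y\in B}\delta_{xy}(\mu).
$$
Join $x$ to $y$ in $B$ by adjusting the coordinates one after the other. Then $\sigma_{xy}$ is
a product of exchanges along the bonds of this path, in which each bond appears at most
twice. A given bond lies on at most $C\ell^{d+1}$ of these paths. By the subadditivity of
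$\delta_\sigma$,
$$
\mu(F-SF)\leq C\ell\sum_{b\subset I}\delta_b(\mu).
$$
Together with \eqref{split} and \eqref{up1}, this proves \eqref{up}. \qed

\section{Entropy estimates}\label{s5}

This section contains the two estimates which rely on dissipation. The first one controls the
last term of \eqref{jump}. The use of entropy production to measure the distance to local
equilibrium goes back to~\cite{GPV}, and local versions go back to Fritz~\cite{Fritz}. Here
$\delta_b$ involves the law of the whole configuration rather than a marginal. For this
reason we work with a conditional entropy.

\begin{lemma}\label{lemdiss}
Assume that $\mu_0$ charges every configuration. For every cube $Q$ of side $L+1$ and every
$s\geq0$,
$$
\int_s^{s+L}\sum_{b\subset Q}\delta_b(\mu_t)^2\,dt\leq CL^d .
$$
\end{lemma}

{\bf Proof of Lemma~\ref{lemdiss}:} The law $\mu_t$ charges every configuration as well. Let
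$\Ent$ be the Shannon entropy, and let
$$
h(\mu):=\Ent(\mu)-\Ent(\mu|_{Q^c})
$$
be the conditional entropy of the coordinates in $Q$ given the other ones. The function $h$
is concave and takes values in $[0,|Q|\log2]$. Let $K_{xy}\mu$ be the image of $\mu$ under the
map which moves a particle from $x$ to $y$ when this is possible, and does nothing otherwise.
Then
$$
\frac d{dt}h(\mu_t)=\sum_{x,k}p(k)\,h_{x,x+k},\qquad
h_{xy}:=h'(\mu_t)\cdot(K_{xy}\mu_t-\mu_t).
$$
We drop the index $t$. By concavity, $h_{xy}\geq h(K_{xy}\mu)-h(\mu)$.

If $x,y\notin Q$, the map acts only on the variables on which we condition. It cannot decrease
the conditional entropy, so $h_{xy}\geq0$.

If exactly one of $x,y$ lies in $Q$, we use the fact that modifying one coordinate changes an
entropy by at most $\log2$. This gives $h_{xy}\geq-3\log2$. There are at most $CL^{d-1}$ terms
of this kind.

If $x,y\in Q$, the marginal on $Q^c$ is unchanged. With the inequality
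$a\log(a/a')\geq(\sqrt a-\sqrt{a'})^2+a-a'$, we get
\begin{align*}
h_{xy}&=\sum_{\eta:\,\eta_x=1,\,\eta_y=0}\mu(\eta)\log\frac{\mu(\eta)}{\mu(\sigma_{xy}\eta)}\\
&\geq\sum_{\eta:\,\eta_x=1,\,\eta_y=0}\Big(\sqrt{\mu(\eta)}-\sqrt{\mu(\sigma_{xy}\eta)}\Big)^2
+\mu(\eta_x)-\mu(\eta_y).
\end{align*}
By the Cauchy-Schwarz inequality, the last sum is at least $\delta_{xy}(\mu)^2/8$. For fixed
$k$, the sum of $\mu(\eta_x)-\mu(\eta_{x+k})$ over the sites $x$ such that $x,x+k\in Q$
telescopes, and its absolute value is at most $CL^{d-1}$.

Using \eqref{irred}, we arrive at
$$
\frac d{dt}h(\mu_t)\geq c\sum_{b\subset Q}\delta_b(\mu_t)^2-CL^{d-1}.
$$
It remains to integrate over $[s,s+L]$. \qed

\medskip

The second estimate describes the evolution of $Z$ between two projections. The computation
is dual to the relative entropy method~\cite{Yau}, and the treatment of the quadratic term
by a flow follows~\cite{JM}. The restriction to $F\in\cF$ is what allows us to bound the
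error by $\TV(v)$, with no Gronwall factor.

\begin{lemma}\label{lemflow}
Let $v$ solve \eqref{MF} on $[s_0,s_1]\subset\R_+$, with values in $[\theta,1-\theta]$ and
$\|\nabla v\|_\infty\leq2\lambda$. Then
$$
Z(\mu_{s_1},v(s_1))\leq Z(\mu_{s_0},v(s_0))+C\theta\int_{s_0}^{s_1}\TV(v(t))\,dt .
$$
\end{lemma}

{\bf Proof of Lemma~\ref{lemflow}:} Let $F_{s_1}\in\cF$ and $F_t=P_{s_1-t}F_{s_1}$. By
Proposition~\ref{propstab} we have $F_t\in\cF$, and $\mu_t(F_t)$ does not depend on $t$. It is
therefore enough to show that
\begin{equation}\label{goal}
-\theta\,\frac d{dt}\Lambda_{v(t)}(F_t)\leq C\theta^2\,\TV(v(t)).
\end{equation}
We fix $t$ and omit it from the notation. We write $\langle H\rangle=\nu_v(H)$ and
$$
G:=\frac{e^{\theta F}}{\langle e^{\theta F}\rangle},\qquad \chi_x:=v_x(1-v_x),\qquad
\xi_x:=\frac{\eta_x-v_x}{\chi_x}.
$$
For $x\neq y$, set $\Delta_{xy}H:=H|_{\eta_x=0,\eta_y=1}-H|_{\eta_x=1,\eta_y=0}$. Integrating
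over $\eta_x$ and $\eta_y$, one checks that
\begin{gather}
\langle D_xH\rangle=\langle H\xi_x\rangle,\label{ipp}\\
\langle\Delta_{xy}H\rangle=\langle D_yH\rangle-\langle D_xH\rangle
+(v_y-v_x)\langle D_xD_yH\rangle.\label{ident}
\end{gather}
Changing one coordinate multiplies $G$ by a factor between $e^{-\theta}$ and $e^\theta$. Hence
\begin{equation}\label{DG}
|D_xG|+|D_xD_yD_{y'}G|\leq C\theta G,\qquad|\Delta_{xy}G|\leq C\theta G\,|\Delta_{xy}F| .
\end{equation}
Since $\theta\leq v\leq1-\theta$, property \eqref{osc} shows that $v_y/v_x$,
$(1-v_y)/(1-v_x)$ and $\chi_y/\chi_x$ lie between $c$ and $C$ when $|x-y|_1\leq2d\ell+r$. We
use this repeatedly. For a bond $b$, we denote by $\chi_b$ the value of $\chi$ at one of its
ends.
\smallskip

{\it Step 1: a moment bound.} Let $Y=\sum_yc_y\xi_y$ with real coefficients $c_y$. We claim
that
\begin{equation}\label{moment}
\langle GY^2\rangle\leq C\sum_y\frac{c_y^2}{\chi_y}+C\theta^2\Big(\sum_y|c_y|\Big)^2 .
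\end{equation}
Indeed $D_yY=c_y/\chi_y$, so that \eqref{DG} gives
$|D_y(GY)|\leq C\theta G|Y|+CG|c_y|/\chi_y$. By \eqref{ipp} and $\langle G\rangle=1$,
$$
\langle GY^2\rangle=\sum_yc_y\langle D_y(GY)\rangle\leq
C\theta\langle GY^2\rangle^{1/2}\sum_y|c_y|+C\sum_y\frac{c_y^2}{\chi_y},
$$
and \eqref{moment} follows from the Young inequality.
\smallskip

{\it Step 2: consistency error and dissipation.} As $\partial_tF=-\cL F$, the left hand side
of \eqref{goal} equals
$$
\theta\langle G\,\cL F\rangle-\sum_x\frac{dv_x}{dt}\langle D_xG\rangle .
$$
We have $\theta\langle G\,\cL F\rangle=\langle\cL G\rangle-\cD$, where, with
$\psi(a)=e^a-1-a\geq0$,
$$
\cD:=\sum_{x,k}p(k)\big\langle\eta_x(1-\eta_{x+k})\,G\,\psi(\theta\Delta_{x,x+k}F)\big\rangle .
$$
Since $\psi(a)\geq ca^2$ for $|a|\leq2$, assumption \eqref{irred} gives
\begin{equation}\label{Dlow}
\cD\geq c\,\theta^2\sum_b\chi_b\big\langle G(\Delta_bF)^2\big\rangle,
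\end{equation}
where $b$ ranges over oriented bonds. Next,
$$
\langle\cL G\rangle=\sum_{x,k}p(k)\,v_x(1-v_{x+k})\langle\Delta_{x,x+k}G\rangle .
$$
We insert \eqref{ident} in this sum. By \eqref{MF}, the terms of first order add up to
$\sum_x\frac{dv_x}{dt}\langle D_xG\rangle$. The left hand side of \eqref{goal} is thus equal to
$R-\cD$, where
$$
R:=\sum_{x,k}a_{xk}\langle D_xD_{x+k}G\rangle,\qquad
a_{xk}:=p(k)\,v_x(1-v_{x+k})(v_{x+k}-v_x).
$$
Setting $\omega_x=\sum_kp(k)|v_{x+k}-v_x|$, we have
\begin{equation}\label{omega}
\sum_k|a_{xk}|\leq C\chi_x\omega_x,\qquad\omega_x\leq C\lambda,\qquad
\sum_x\omega_x\leq C\,\TV(v).
\end{equation}

{\it Step 3: absorption of the error.} In $\langle D_xD_{x+k}G\rangle$, we move the second
site along the path of Lemma~\ref{lempath} translated by $x$. This path does not meet $x$. On
each bond $b=(y,y')$ of the path we apply \eqref{ident} to $H=D_xG$. Taking the expectation
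over the path, we get $R=R_1+R_2+R_3$ with
\begin{align*}
R_1&:=\sum_{x,k}a_{xk}\sum_yq_k(y-x)\langle D_yD_xG\rangle,\\
R_2&:=\sum_{x,k}a_{xk}\sum_{b=(y,y')}\varphi_k(b-x)\,(v_{y'}-v_y)\langle D_yD_{y'}D_xG\rangle,\\
R_3&:=-\sum_{x,k}a_{xk}\sum_b\varphi_k(b-x)\langle D_x\Delta_bG\rangle .
\end{align*}

By \eqref{ipp}, the inner sum in $R_1$ is $\langle Y\,D_xG\rangle$ with
$Y=\sum_yq_k(y-x)\xi_y$. According to \eqref{DG}, \eqref{moment} and \eqref{P1}, its absolute
value is at most
$$
C\theta\big(\ell^{-d}\chi_x^{-1}+\theta^2\big)^{1/2}\leq C\theta^2\chi_x^{-1/2}.
$$
By \eqref{DG} and \eqref{P2}, the inner sum in $R_2$ is bounded by
$C\ell\lambda\theta\leq C\theta^2$. With \eqref{omega}, we obtain
\begin{equation}\label{R12}
|R_1|+|R_2|\leq C\theta^2\,\TV(v).
\end{equation}

Using \eqref{ipp} once more, we write $R_3=-\sum_b\langle Y_b\,\Delta_bG\rangle$, where
$$
Y_b:=\sum_xc_{bx}\xi_x,\qquad c_{bx}:=\sum_ka_{xk}\varphi_k(b-x).
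$$
The second bound in \eqref{DG}, the Young inequality and \eqref{Dlow} give
$$
|R_3|\leq C\theta\sum_b\big\langle G\,|\Delta_bF|\,|Y_b|\big\rangle\leq
\cD+C\sum_b\chi_b^{-1}\langle GY_b^2\rangle .
$$
Let $\varphi$ be the sum of the $\varphi_k$ over the support of $p$. Then
$|c_{bx}|\leq C\chi_x\omega_x\varphi(b-x)$ and $\sum_x\varphi(b-x)\leq C\ell$. From
\eqref{moment} and the Cauchy-Schwarz inequality,
$$
\chi_b^{-1}\langle GY_b^2\rangle\leq
C\sum_x\omega_x^2\Big(\varphi(b-x)^2+\theta^2\ell\,\varphi(b-x)\Big).
$$
We sum over $b$ and use Lemma~\ref{lempath}, \eqref{omega} and \eqref{P2}:
$$
|R_3|-\cD\leq C(g+\theta^2\ell^2)\sum_x\omega_x^2\leq
C(g+\theta^2\ell^2)\,\lambda\,\TV(v)\leq C\theta^2\,\TV(v).
$$
Together with \eqref{R12}, this proves \eqref{goal}. \qed

\section{Proof of Theorem~\ref{thm} and of its corollary}\label{s6}

{\bf Proof of Theorem~\ref{thm}:} We have $W(\nu_{\bar v(0)},\nu_{u^N(0)})\leq\theta N^d$. By
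Proposition~\ref{propstab}, it is thus enough to treat the case $\mu_0=\nu_{\bar v(0)}$ and to
show that
\begin{equation}\label{final}
W\big(\mu_{Nt},\nu_{u^N(t)}\big)\leq CM\theta N^d .
\end{equation}
This initial law charges every configuration.

Let $v$ be the reference profile of Section~\ref{s3}. For $z\in\{0,\dots,L-1\}^d$ and
$s\in[0,L]$, we follow the quantity $Z(\mu_{t'},v^z(t'+s))$ as $t'$ goes from $0$ to $Nt$. By
Lemma~\ref{lemZ} and \eqref{close}, its initial value is at most $CM\theta N^d$. By
Lemma~\ref{lemZ}, \eqref{close} and \eqref{vbar}, its final value is at least
$W(\mu_{Nt},\nu_{u^N(t)})-CM\theta N^d$. By Lemmas~\ref{lemflow} and~\ref{lemref}, its total
increase between projections is at most $C\theta\cdot NT\cdot MN^{d-1}$.

The projections occur at the times $t'=t_n-s$ which belong to $(0,Nt]$. They satisfy
$0<t_n\leq NT+L$, and Lemma~\ref{lemjump} applies to each of them with $A=A_n-z$. By
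\eqref{layer}, the terms $C\theta|A_n|$ add up to at most $CM\theta N^d$. We obtain
\begin{equation}\label{sum}
W\big(\mu_{Nt},\nu_{u^N(t)}\big)\leq CM\theta N^d+\mathrm{I}(z,s)+C\,\mathrm{II}(z,s),
\end{equation}
where
\begin{align*}
\mathrm{I}(z,s)&:=\sum_{n:\,0<t_n-s\leq Nt}
\mu_{t_n-s}\Big(\|w-v^z(t_n)\|_1-\|w-v^z(t_n-)\|_1\Big),\\
\mathrm{II}(z,s)&:=\ell\sum_{n:\,0<t_n-s\leq Nt}\ \sum_{y\in A_n}\sum_{i=1}^d
\delta_{y-z,\,y-z+e_i}(\mu_{t_n-s}).
\end{align*}
The left hand side of \eqref{sum} depends neither on $z$ nor on $s$, so we may average over
these variables.

The box averages $w$ do not depend on $z$. For fixed $s$, we apply Lemma~\ref{lemproj}\,(iii)
to each configuration. With \eqref{layer} and \eqref{P1}, this gives
$$
\av_z\mathrm{I}(z,s)\leq\frac1{\lambda L}\sum_nE_n\leq\theta N^d .
$$

Now fix $n$, $y$ and $i$. As $z$ varies, the bonds $\{y-z,y-z+e_i\}$ are distinct and lie in
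one cube of side $L+1$. As $s$ varies, the positive times $t_n-s$ lie in one interval of
length $L$. By the Cauchy-Schwarz inequality and Lemma~\ref{lemdiss},
$$
\frac1L\int_0^L\av_z\,\delta_{y-z,\,y-z+e_i}(\mu_{t_n-s})\,\mathbf{1}_{\{s<t_n\}}\,ds\leq
\Big(\frac{CL^d}{L^{d+1}}\Big)^{1/2}\leq CL^{-1/2}.
$$
The bound \eqref{layer} on the volume of the layers and \eqref{P1} then yield
$$
\frac1L\int_0^L\av_z\mathrm{II}(z,s)\,ds\leq C\ell L^{-1/2}\sum_{0<t_n\leq NT+L}|A_n|
\leq CM\theta N^d .
$$
This proves \eqref{final}. \qed

\medskip

{\bf Proof of Corollary~\ref{cor}:} Write $\nu=\nu_{u^N(t)}$. For any choice of signs
$\epsilon_x$, the function $\sum_x\epsilon_x\Psi(\eta^x)$ belongs to $C_\Psi\cF$.
Theorem~\ref{thm} therefore gives
$$
\sum_x\Big|\int\Psi(\eta^x)\,d(\mu_{Nt}-\nu)(\eta)\Big|\leq C_\Psi MN^{d-\alpha}.
$$
Replacing $\int\Psi(\eta^x)\,d\nu$ by $\widetilde\Psi(u^N_x(t))$ for all $x$ costs at most
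$C_\Psi\TV(u^N(t))$, which is bounded by \eqref{TVu}. This proves (i).

For (ii), the function $F(\eta)=\|w(\eta)-u^N(t)\|_1$ belongs to $\cF$, so that
$\mu_{Nt}(F)\leq\nu(F)+CMN^{d-\alpha}$. Under $\nu$, each $w_x$ has variance at most $n^{-d}$.
By the discrete Poincar\'e inequality in each box,
$\sum_x|\nu(w_x)-u^N_x(t)|\leq Cn\,\TV(u^N(t))$. Hence
$\nu(F)\leq N^dn^{-d/2}+CMnN^{d-1}$. \qed

\end{document}
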